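\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\zi}{\z[\frac{1}{p}]}
\newcommand{\p}{\dim_{\zi}}
\newcommand{\lo}{\rightarrow}
\newcommand{\tr}{{\rm tr}}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1.} }{$\blacksquare$\par\bigskip}

\begin{document}

\title{\bf On $p$-adic actions raising dimension by $3$\\ and to infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Levin described the $(n+2)$-dimensional orbit spaces of actions of the $p$-adic integers $A_p$ on $n$-dimensional compacta, $n\geq 2$. We describe all finite-dimensional orbit spaces, for every $n\geq 1$: a finite-dimensional compactum $X$ is the orbit space of an action of $A_p$ on a compactum of dimension at most $n$ if and only if $\p X\leq n$ and $\dim_{\z_p}X\leq n+2$. In particular $A_p$ can raise dimension by $3$, so Yang's bound is sharp. The criterion fails for infinite-dimensional $X$. We also construct free actions of $A_p$ raising dimension by $2$, and a free action on a $1$-dimensional compactum with an infinite-dimensional orbit space.
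\bigskip
\\
{\bf Math. Subj. Class.:} 55M10, 22C05 (54F45, 57S10)
\end{abstract}

\section{Introduction}

The dimension theory of actions of the $p$-adic integers $A_p$ grew out of the Hilbert--Smith conjecture, which reduces to excluding effective actions of $A_p$ on connected manifolds. (A proof of the conjecture was recently announced in \cite{openai}. Nothing below depends on it.) Yang \cite{yang} proved that if $A_p$ acts on an $n$-dimensional compactum (compact metric space) $Z$, then $Z/A_p$ is either infinite-dimensional or of dimension at most $n+3$; see also \cite{brw}. Raymond and Williams \cite{rw} reached the value $n+2$ for $n\geq 2$, and in their announcement \cite{rw0} of 1960 they noted that no example with $n+3$ was known. Levin simplified their construction in \cite{levin-rw}. In \cite{levin} he determined which $(n+2)$-dimensional compacta arise in this way for $n\geq 2$, and left open both the case $n=1$ and the value $n+3$.

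For an abelian group $M$, the cohomological dimension $\dim_M X$ of a compactum $X$ is at most $n$ if the \v Cech groups $H^q(X,A;M)$ vanish for all $q>n$ and all closed $A\subset X$. We write $\z_m=\z/m\z$. Levin's condition on an $(n+2)$-dimensional $X$ is $\p X\leq n$. Our main result removes the restrictions $\dim X=n+2$ and $n\geq 2$.

\begin{theorem}\label{main}
Let $n\geq 1$ and let $X$ be a finite-dimensional compactum. There is an action of $A_p$ on a compactum $Z$ with $\dim Z\leq n$ and $Z/A_p=X$ if and only if
$$\p X\leq n\quad\mbox{and}\quad \dim_{\z_p}X\leq n+2 .$$
\end{theorem}

The necessity of these conditions goes back to \cite{yang,brw}; the new part is their sufficiency. They are satisfied by some compacta of dimension $n+3$.

It remains to consider infinite-dimensional orbit spaces. Other Cantor groups can raise dimension to infinity \cite{dw,levin-rational}, but no such action of $A_p$ was known \cite{dr-hs}. It was also unknown whether a free action of $A_p$ can raise dimension by $2$ \cite{levin-free}.

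\begin{theorem}\label{free}
${}$

(i) For every $n\geq 1$ there is a free action of $A_p$ on an $n$-dimensional compactum $Z$ with $\dim Z/A_p=n+2$.

(ii) There is a free action of $A_p$ on a $1$-dimensional compactum $Z$ with $\dim Z/A_p=\infty$.
\end{theorem}

Levin \cite{levin-free} conjectured that a compactum $X$ with $\p X=1$ and $\dim X\geq n+2$ is never the orbit space of a free action on an $n$-dimensional compactum, and he proved this for $3<\dim X<\infty$. Theorem \ref{free} with $n=1$ disproves the conjecture in both remaining cases. The two theorems together give the complete list of dimensions.

\begin{corollary}\label{list}
Let $n\geq 1$. The dimensions of the orbit spaces of actions of $A_p$ on $n$-dimensional compacta are exactly $n$, $n+1$, $n+2$, $n+3$ and $\infty$. For free actions they are exactly $n$, $n+1$, $n+2$ and $\infty$.
\end{corollary}

Finally, the one hypothesis left in Theorem \ref{main} cannot be dropped.

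\begin{theorem}\label{sharp}
For every $n\geq 1$ there is an infinite-dimensional compactum $X$ with $\p X=1$ and $\dim_{\z_p}X\leq n+2$ which is not the orbit space of an action of $A_p$ on a compactum of dimension at most $n$.
\end{theorem}

Our main tool is a direct limit of cyclic products of spheres, which is studied in Section 2. Section 3 contains the extension properties used in Section 4 to prove Theorem \ref{main}. Sections 5 and 6 contain the proofs of Theorems \ref{free} and \ref{sharp}. In Section 7 we derive Corollary \ref{list} and correct a side remark of \cite{levin} that conflicts with Theorem \ref{main}.

\section{Auxiliary constructions and properties}

Throughout, $G=A_p$, $G_k=p^kA_p$, $G/G_k=\z_{p^k}$ and $D=\z_{p^\infty}=\zi/\z$. The letter $t$ stands for the action of $1\in G$. An action is {\bf periodic} if some $G_k$ acts trivially. For a $G$-module $M$, the invariants and coinvariants are $M^G=\ker(t-1)$ and $M_G={\rm coker}(t-1)$.

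Fix $n\geq 1$. For $r,m\geq 0$ let $I_m=\{1,\dots,r\}\times\z_{p^m}$, and let $E_m=E_m(r)$ be the space of functions $v:I_m\lo S^n$, with the action $(hv)(i,g)=v(i,g+h)$. The projection $I_{m+1}\lo I_m$ identifies $E_m$ with the fixed point set of $G_m$ in $E_{m+1}$. Put
$$E=E(r)=\bigcup_m E_m,\qquad P=P(r)=E/G,$$
with the direct limit topologies. Thus $E$ consists of the locally constant functions $\{1,\dots,r\}\times G\lo S^n$.

Write $S^n=[0,1]^n/\partial[0,1]^n$. The {\bf support} of $v\in E_m$ is the set of indices at which $v$ differs from the base point. Each of the $n$ coordinates of the cube defines a weak linear ordering of the support. The points with a given non-empty support and given orderings form a product of $n$ open simplexes of positive dimension. These cells and the base point make $E$ a CW-complex with subcomplexes $E_m$. The group permutes the cells, and an element preserving a cell fixes it pointwise. Hence $P$ is a CW-complex too. In both complexes all cells except the base point have dimension at least $n$.

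The homology of cyclic products is a classical subject \cite{swan}. We need only the following facts about the limit.

\begin{proposition}\label{cyclic}
${}$

(i) $\tilde H_q(E)=0$ for $q<n$, and $\tilde H_q(E)_G$ is a $\zi$-module for every $q$.

(ii) $P$ is $(n-1)$-connected, $\pi_1(P)$ is abelian, and $\tilde H_q(P;D)=0$ for $q\leq n+2$.
\end{proposition}

\begin{pf}
(i) The first statement is clear. The group $\tilde H_*(E_m)$ is free abelian, with the K\"unneth basis $e_S$ indexed by the non-empty sets $S\subset I_m$. Let $\Phi_{m+1}\subset\tilde H_*(E_{m+1})$ be spanned by those $e_{S}$ for which $S$ projects injectively to $I_m$. No such $S$ is preserved by $G_m/G_{m+1}$, and this subgroup lies in every non-trivial subgroup of $\z_{p^{m+1}}$. Hence $\Phi_{m+1}$ is a free module over the group ring of $\z_{p^{m+1}}$.

The inclusion $E_m\subset E_{m+1}$ is a product of diagonal maps $S^n\lo (S^n)^p$, so it sends $\tilde H_*(E_m)$ into $\Phi_{m+1}$. Thus $\tilde H_*(E)=\varinjlim\Phi_m$, and both this group and its coinvariants are torsion free. The image in $\Phi_{m+1}$ of an element of $\tilde H_*(E_m)$ is fixed by $G_m/G_{m+1}$. By freeness it is the sum of the $p$ translates of some element under this subgroup, so it is divisible by $p$ in the coinvariants. This proves (i).

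(ii) The connectivity follows from the cell structure. Every $1$-cell of $E$ is a loop, so the abelian group $\pi_1(E)$ maps onto $\pi_1(P)$.

Let $C$ be the reduced cellular chain complex of $E$. It consists of direct sums of permutation modules of finite orbits, $C_G$ is the reduced chain complex of $P$, and the sequence
$$0\lo C^G\otimes D\lo C\otimes D\stackrel{t-1}{\longrightarrow}C\otimes D\lo C_G\otimes D\lo 0$$
is exact. We make three observations.

(a) {\it The map $\tilde H_q(E;D)\lo\tilde H_q(P;D)$ is zero.} Indeed, it factors through $\tilde H_q(E)_G\otimes D$, which vanishes by (i).

(b) {\it Every invariant class in $\tilde H_q(E;D)$ is represented by a cycle of $C^G\otimes D$.} Such a class comes from an invariant element of some $\Phi_m\otimes D$. By freeness this element is $\sum_{g\in\z_{p^m}}gy$ for some $y$, and we take the same sum for a cycle of $E_m$ representing $y$.

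(c) {\it The map $H_q(C^G\otimes D)\lo\tilde H_q(E;D)$ is injective for $q\leq n$.} There are no chains in degrees below $n$, so we need only consider $H_n(C^G)\otimes D\lo H_n(E)\otimes D$. The group $H_n(E)$ consists of the locally constant integer functions on $\{1,\dots,r\}\times G$. Its invariants form the direct summand $H_n(E_0)$, and $H_n(C^G)$ maps onto this summand. The kernel is a torsion group, since an invariant cycle that bounds in $E_m$ bounds an invariant chain after multiplication by $p^m$. Tensoring with $D$ kills torsion groups, and (c) follows.

Now let $q\leq n+2$ and let $c\in C_q\otimes D$ project to a cycle of $P$. Then $\partial c=(t-1)b$ for some $b$, and $\partial b$ is a cycle of $C^G\otimes D$ of degree at most $n$. By (c) we can change $b$ by a chain of $C^G\otimes D$ so that $\partial b=0$. The class of $b$ is then invariant, so by (b) we have $b=b'+\partial a$ with $(t-1)b'=0$. Therefore $c-(t-1)a$ is a cycle of $E$ with the same projection as $c$. By (a) this projection is a boundary.
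\end{pf}

A {\bf partial map} of a compactum $Y$ is a map $f:B\lo K$ from a closed set $B\subset Y$ to a CW-complex. The complex $K$ is an {\bf absolute extensor} for $Y$ if all partial maps of $Y$ to $K$ extend over $Y$. We say that $\omega:Y'\lo Y$ {\bf resolves} $f$ if $f\circ\omega:\omega^{-1}(B)\lo K$ extends over $Y'$. This depends only on the homotopy class of $f$. We will use the following standard scheme.

\begin{proposition}\label{scheme}
Let finitely many countable CW-complexes be given. Suppose that an inverse sequence of compacta $Y_0\leftarrow Y_1\leftarrow\cdots$ is built by induction, and that at infinitely many steps $i$ we can choose $Y_{i+1}\lo Y_i$ to resolve any one prescribed partial map of $Y_i$ to one of these complexes. Then the construction can be arranged so that all the complexes are absolute extensors for $\varprojlim Y_i$.
\end{proposition}

\begin{pf}
In each $Y_j$ fix countably many closed sets that include arbitrarily small neighborhoods of every closed set. On each of them fix representatives of the countably many homotopy classes of maps to the given complexes. By a diagonal enumeration, arrange that each of these partial maps is pulled back to some $Y_i$ and resolved at step $i$. Every partial map of the limit is homotopic to a restriction of the pull-back of one of them, and therefore extends.
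\end{pf}

\section{Properties related to cohomological dimension and extension of maps}

We use the following known results; see \cite{dr-survey} for background.

\begin{enumerate}
\item[(1)] For a compactum $X$, $\dim_M X\leq n$ if and only if $K(M,n)$ is an absolute extensor for $X$. If $\dim X<\infty$ then $\dim X=\dim_\z X$. We have $\dim_MX\leq\p X$ for every $\zi$-module $M$, $\dim_MX\leq\dim_{\z_p}X$ for every $p$-torsion group $M$, and $\dim_\z X\leq\max\{\p X,\dim_{\z_p}X+1\}$.

\item[(2)] (Dranishnikov \cite{dr-ext}) A simply connected CW-complex $K$ is an absolute extensor for a finite-dimensional compactum $X$ if $\dim_{H_q(K)}X\leq q$ for all $q\geq 2$.

\item[(3)] (Dranishnikov \cite{dr-split} for ``only if'', Dydak \cite{dydak} for ``if'') The join $K*L$ of countable CW-complexes is an absolute extensor for a compactum $X$ if and only if $X=A\cup B$, where $K$ is an absolute extensor for $A$ and $L$ is an absolute extensor for $B$.

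\item[(4)] A subset of dimension at most $n$ of a compactum lies in a $G_\delta$-set of dimension at most $n$. If a separable metric space is a countable union of closed sets for which $K$ is an absolute extensor, then $K$ is an absolute extensor for the whole space.
\end{enumerate}

The next proposition contains the relations of \cite{yang,brw} that we need. In view of the correction made in Section 7 we include a proof.

\begin{proposition}\label{yang}
Let $G$ act on a compactum $Z$ with $\dim Z\leq n$, and let $X=Z/G$. Then $\p X\leq n$ and $\dim_{\z_p}X\leq n+2$, and the non-free orbits form a countable union of compacta of dimension at most $n$. If the action is free then $\dim_{\z_p}X\leq n+1$.
\end{proposition}

\begin{pf}
Let $F_k\subset X$ be the image of the fixed point set of $G_k$. It is the quotient of a closed subset of $Z$ by a finite group, so $\dim F_k\leq n$. The non-free orbits form the set $\bigcup F_k$.

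Let $\pi:Z\lo X$ be the projection, $M$ an abelian group and ${\cal A}=\pi_*M$. The stalks of the sheaf $\cal A$ consist of the locally constant functions on the orbits. The orbits are $0$-dimensional, so $H^q_c(U;{\cal A})=H^q_c(\pi^{-1}(U);M)=0$ for $q>n$ and every open $U\subset X$. For $M=\zi$, averaging over $G$ splits the inclusion $M\lo\cal A$. Hence $\p X\leq n$.

For $M=\z_p$ consider the exact sequence
$$0\lo\z_p\lo{\cal A}\stackrel{t-1}{\longrightarrow}{\cal A}\lo{\cal C}\lo 0 .$$
It gives epimorphisms $H^q_c(U;{\cal C})\lo H_c^{q+2}(U;\z_p)$ for $q\geq n$. The sheaf $\cal C$ is the increasing union of the images ${\cal C}_k$ of the subsheaves of $G_k$-invariant functions. A $G_k$-invariant $\z_p$-valued function on $\z_{p^{k+1}}$ has sum zero, and so lies in the image of $t-1$. Hence ${\cal C}_k$ vanishes outside $F_k$. Thus $H^q_c(U;{\cal C})=0$ for $q>n$, and ${\cal C}=0$ if the action is free.
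\end{pf}

\begin{proposition}\label{extensor}
Let $X$ be a finite-dimensional compactum with $\p X\leq n$ and $\dim_{\z_p}X\leq n+2$. Then every $P(r)$ is an absolute extensor for $X$.
\end{proposition}

\begin{pf}
We prove this for any CW-complex $K$ with the properties listed in (ii) of Proposition \ref{cyclic}. For such a complex the map $\tilde H_q(K)\lo\tilde H_q(K)\otimes\zi$ is bijective for $q\leq n+1$ and onto for $q=n+2$.

Assume first that $K$ is simple, that is, $\pi_1(K)$ acts trivially on all homotopy groups. This is automatic for $n\geq 2$. Apply the Whitehead theorem for simple spaces to the localization of $K$ away from $p$. It shows that $\pi_q(K)\lo\pi_q(K)\otimes\zi$ is also bijective for $q\leq n+1$ and onto for $q=n+2$. Thus $\pi_n(K)$ and $\pi_{n+1}(K)$ are $\zi$-modules, and $\pi_{n+2}(K)$ is an extension of a $\zi$-module by a $p$-torsion group. By (1), $\dim X\leq n+3$ and $H^{q+1}(X,A;\pi_q(K))=0$ for all $q\geq 1$ and all closed $A$. So all obstructions to extending a map $A\lo K$ vanish.

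Now let $n=1$. We reduce to the previous case by killing Whitehead products, in the spirit of Casson's finger moves. The telescope $T$ of degree $p$ maps of the circle is a $K(\zi,1)$, hence an absolute extensor for $X$. We claim:

\medskip
{\it If $X'\subset X$ is closed, $f=(f_1,f_2):X'\lo T\times S^q$ is a map and $A'=f^{-1}(T\vee S^q)$, then $f|A'$ extends to a map $X'\lo T\vee S^q$.}
\medskip

Indeed, let $c:S^q\lo S^q$ be homotopic to the identity relative to the base point and collapse an open neighborhood $U$ of this point. On $A'\cap f_2^{-1}(S^q\setminus U)$ the map $f_1$ takes only the base point as a value. Hence there is $f_1':X'\lo T$ that equals $f_1$ on $A'$ and sends $f_2^{-1}(S^q\setminus U)$ to the base point. Then $(f_1',c\circ f_2)$ maps $X'$ to $T\vee S^q$, and on $A'$ it is homotopic to $f$ within $T\vee S^q$. The claim follows from the homotopy extension theorem.

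Put $K_0=K$ and construct $K_{j+1}\supset K_j$ as follows. For each $q\geq 2$ and each pointed homotopy class of maps $T\vee S^q\lo K_j$, attach to $K_j$ the mapping cylinder of a cellular representative, and glue $T\times S^q$ to its free end. Let $K'=\bigcup K_j$. Up to homotopy only cells of dimension at least $3$ are added, and $\tilde H_*(T\wedge S^q;D)=0$. So $K'$ has the same fundamental group and the same homology with coefficients in $D$ as $K$.

The group $\pi_1(K_j)=H_1(K)$ is a $\zi$-module, so each of its elements is carried by a map $T\lo K_j$. Hence its action on $\pi_q(K_j)$ becomes trivial in $K_{j+1}$. Thus $K'$ is simple, and is an absolute extensor for $X$.

A partial map of $X$ to $K$ therefore extends to a map $X\lo K_{j+1}$ for some $j$. The image meets finitely many of the products attached at the last stage. By the claim we can replace the map, on the preimage of each product, by a map to the corresponding wedge. Retracting the mapping cylinders gives an extension with values in $K_j$. Repeating this we arrive at $K_0=K$.
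\end{pf}

We also need a general position property of maps to orbit spaces.

\begin{proposition}\label{position}
Let $Q$ be a finite-dimensional compactum with $\dim_{\z_p}Q\leq 1$. Let a finite cyclic $p$-group $H$ act smoothly on a closed manifold $N$, and suppose that the points with non-trivial stabilizer form a submanifold of codimension at least $\dim Q+3$. Then every map $\phi:Q\lo N/H$ can be approximated arbitrarily closely by maps into the set $\Omega$ of free orbits.
\end{proposition}

\begin{pf}
Call an open set $U\subset N/H$ good if $U\cap\Omega$ is a non-empty absolute extensor for $Q$. The orbit of a point $v$ has arbitrarily small neighborhoods $U=V/H_v$, where $V$ is a ball on which the stabilizer $H_v$ acts linearly. These are good. Indeed, by the codimension assumption $U\cap\Omega$ is connected, has fundamental group $H_v$, and has $\pi_q=0$ for $2\leq q\leq\dim Q+1$. So a $K(H_v,1)$ is obtained from it by attaching cells of dimension greater than $\dim Q$. By (1) this $K(H_v,1)$ is an absolute extensor for $Q$, and maps of $Q$ can be pushed off the attached cells.

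The space $N/H$ is a compact polyhedron, of dimension $d$ say. Given $\epsilon_d>0$, choose $\epsilon_{d-1},\dots,\epsilon_{-1}>0$ so that every set of diameter at most $3\epsilon_{j-1}$ lies in a good set of diameter less than $\epsilon_j$ and $\epsilon_{j-1}<\epsilon_j$. Triangulate $N/H$ with mesh less than $\epsilon_{-1}$. By induction on $j$ we define a map $\psi$ to $\Omega$ on the preimage of the $j$-skeleton, $\epsilon_j$-close to $\phi$. For a $j$-simplex $\Delta$, the set $\Delta\cup\psi(\phi^{-1}(\partial\Delta))$ has diameter at most $3\epsilon_{j-1}$, so it lies in a good set $U$ of diameter less than $\epsilon_j$. Extend $\psi$ over $\phi^{-1}(\Delta)$ as a map to $U\cap\Omega$.
\end{pf}

\section{Proof of Theorem \ref{main}}

Let $X$ be a finite-dimensional compactum with $\p X\leq n$ and $\dim_{\z_p}X\leq n+2$. The join $S^n*K(\z_p,1)$ is simply connected, and its reduced homology is $p$-torsion and vanishes in degrees below $n+2$. By (1) and (2) it is an absolute extensor for $X$. By (3) and (4) we can write $X=A\cup Q$, where $\dim A\leq n$, the set $Q=X\setminus A$ is $\sigma$-compact, and every compact subset of $Q$ has $\dim_{\z_p}\leq 1$. Fix this decomposition.

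By a {\bf $k$-cover} we mean a compactum $Y$ with an action of $\z_{p^k}$ and an identification $Y/\z_{p^k}=X$, such that the action is free over $Q$.

\begin{proposition}\label{step}
For every $k$-cover $Y$ and every partial map $f:B\lo S^n$ of $Y$ there are $m>k$, an $m$-cover $Y'$ and a $G$-equivariant map $\omega:Y'\lo Y$ which induces the identity of $X$ and resolves $f$.
\end{proposition}

\begin{pf}
Let $\pi:Y\lo X$ be the projection and let $F\subset X$ be the closed set over which the action of $\z_{p^k}$ is not free. Since $F\subset A$ and $\pi$ is finite-to-one, $\dim\pi^{-1}(F)\leq n$. So $f$ extends over $B\cup\pi^{-1}(F)$, and then over a neighborhood. We may therefore assume that $B\supset\pi^{-1}(X_0)$, where $X_0$ is a closed neighborhood of $F$.

Take $E_m=E_m(1)$, $m\geq k$, and consider the projection
$$\theta_m:(Y\times E_m)/G\lo X$$
for the diagonal action. A section of $\theta_m$ is also a section of $\theta_{m+1}$. Call a point $(y,v)\in Y\times E_m$ {\it admissible} if
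$$v(g)=f(gy)\quad\mbox{whenever}\quad gy\in B .$$
The set of admissible points is invariant. Call a section admissible if its values are orbits of admissible points.
\medskip

{\bf Step 1: for large $m$ there is an admissible section over $X$.} Over $X_0$ there is one with $m=k$, given by $v(g)=f(gy)$. Cover the closure of $X\setminus X_0$ by closed sets $X_1,\dots,X_l\subset X\setminus F$ over each of which $\pi$ has a section. Assume that an admissible section $s$ is defined over $X^-=X_0\cup\dots\cup X_{i-1}$. We extend it over $X_i$, allowing $m$ to increase.

A section $\sigma$ of $\pi$ over $X_i$ identifies $\theta_m^{-1}(X_i)$ with $X_i\times E_m/G_k$. For $J\subset\z_{p^k}$ consider the closed set
$$X_J=\{x\in X_i:\ a\sigma(x)\in B\ \mbox{ for all } a\in J\},$$
so that $X_\emptyset=X_i$. We extend $s$ over the sets $X_J$ by downward induction on the cardinality of $J$. When we come to $X_J$, the section is already defined on its closed subset
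$$X'_J=X_J\cap\Big(X^-\cup\bigcup_{J'\supsetneq J}X_{J'}\Big).$$

View $v$ as a function on $G$. At a point $x\in X_J$ admissibility requires $v$ to take the constant value $f(a\sigma(x))$ on each coset $a\in J$ of $G_k$. At the points of $X_J\setminus X'_J$ it requires nothing else. The restrictions of $v$ to the other $r=p^k-|J|$ cosets, taken modulo $G_k\cong G$, form a point of $P(r)$. So $s|X'_J$ amounts to a map $X'_J\lo P(r)$, and any extension of this map over $X_J$ gives an admissible section. Such an extension exists by Proposition \ref{extensor}, and by compactness it takes values in a finite stage of $P(r)$. Two different sets $J$ of the same cardinality cause no conflict, because the corresponding sets $X_J$ meet only where $s$ was defined earlier. This completes Step 1.
\medskip

{\bf Step 2: general position.} Fix $m>k$ such that an admissible section exists and $n(p^m-p^{m-1})\geq\dim X+3$. Let $\cal S$ be the space of all sections of $\theta_m$, which is complete in the supremum metric. We show that the sections sending $Q$ to free orbits of $\z_{p^m}$ are dense in $\cal S$.

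Write $Q$ as a countable union of compacta $Q'$, each lying in the interior of a closed set $X'\subset X\setminus F$ over which $\pi$ has a section. The sections that send $Q'$ to free orbits form an open subset of $\cal S$. By the Baire theorem it is enough to show that this subset is dense.

Over $X'$ a section is a map $X'\lo E_m/H$, where $H=G_k/G_m$, and the free orbits of $\z_{p^m}$ correspond to the free orbits of $H$. The points of the manifold $E_m$ with non-trivial stabilizer in $H$ form the submanifold $E_{m-1}$, which has codimension $n(p^m-p^{m-1})$. By Proposition \ref{position} our map can be approximated on $Q'$ by a map into the free orbits. Since $E_m/H$ is a compact ANR, a sufficiently close approximation extends to a map of $X'$ that is close to the original one and equals it on the boundary of $X'$ in $X$. This proves the density.
\medskip

{\bf Step 3: the cover.} The points $(y,v)$ such that, for some $g$, we have $gy\in B$ and $v(g)$ is antipodal to $f(gy)$, form a compact invariant set. The sections avoiding its image form an open subset of $\cal S$, which is non-empty by Step 1. By Step 2 this subset contains a section $s$ that sends $Q$ to free orbits.

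Let $Y'\subset Y\times E_m$ be the preimage of $s(X)$ and let $\omega(y,v)=y$. Then $Y'$ is an $m$-cover and $\omega$ induces the identity of $X$. The map $(y,v)\mapsto v(0)$ is defined on all of $Y'$. On $\omega^{-1}(B)$ it is nowhere antipodal to $f\circ\omega$, and hence homotopic to it. So $\omega$ resolves $f$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
The conditions are necessary by Proposition \ref{yang}. Assume that they hold. Start with the $0$-cover $Y_0=X$ and apply Propositions \ref{step} and \ref{scheme}. We obtain an equivariant inverse sequence of covers $Y_i$ such that $S^n$ is an absolute extensor for $Z=\varprojlim Y_i$, that is, $\dim Z\leq n$. The group $G$ acts continuously on $Z$, and by compactness $Z/G=\varprojlim Y_i/G=X$.
\end{pf}

\section{Proof of Theorem \ref{free}}

We follow the method of \cite{rw,dr-alex}: partial maps of polyhedra are resolved one at a time, while an algebraic invariant is kept non-trivial.

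A {\bf $G$-polyhedron} is a compact polyhedron with a periodic PL action of $G$. Let $\chi_j$ be the character $g\mapsto\exp(2\pi ig/p^j)$ of $G$. Both parts of the theorem use the following two procedures, applied to a $G$-polyhedron $Y$.
\medskip

{\bf Procedure 1.} Let $f:B\lo S^n$ be a partial map of $Y$. After a homotopy we may assume that $f$ extends to a PL map $f:\overline U\lo S^n$, where $U$ is an open neighborhood of $B$ whose complement is a subpolyhedron. For all $m$ such that $G_m$ acts trivially on $Y$, put
$$W_m=\{(y,v)\in Y\times E_m(1):\ v(g)=f(gy)\mbox{ whenever }gy\in U\}.$$
This is a $G$-polyhedron, and $W_m\subset W_{m+1}$. The map $(y,v)\mapsto v(0)$ shows that the projection $\omega_m:W_m\lo Y$ resolves $f$. The procedure replaces $Y$ by $W_m$ for a large $m$.
\medskip

{\bf Procedure 2.} Replace $Y$ by $Y\times S(a\chi_j)$, where $S(a\chi_j)$ is the unit sphere in the sum of $a$ copies of $\chi_j$. All stabilizers in the new $G$-polyhedron lie in $G_j$.
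\medskip

Alternate the two procedures, using Procedure 1 as in Proposition \ref{scheme} and letting $j$ tend to infinity in Procedure 2. The inverse limit $Z$ then has $\dim Z\leq n$, and $G$ acts freely on it.

Let $N_m$ be the mapping cone of $\omega_m:(W_m)_+\lo Y_+$, where $+$ denotes a disjoint base point. Triangulate $Y$ so that $Y\setminus U$ is a subcomplex, the action is simplicial, and an element preserving a simplex fixes it pointwise. Let $e$ be an open $d$-simplex with stabilizer $H=G_l$. The set of all $g$ with $ge\cap U=\emptyset$ is a union of cosets of $H$, say $r$ of them. Identifying $H$ with $G$ by division by $p^l$, we have $\omega_m^{-1}(e)=e\times E_{m-l}(r)$ as $H$-spaces. Building $Y$ by adding one orbit of simplexes at a time, we obtain:

\medskip
$(*)$ {\it The spaces $N_m$ have finite filtrations, of length independent of $m$ and compatible with the inclusions $N_m\subset N_{m+1}$. Up to equivariant homotopy equivalences natural in $m$, the successive quotients have the form $G_+\wedge_H\Sigma^{d+1}E_{m-l}(r)$ with $H=G_l$ and $d\geq 0$.}
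\bigskip

\begin{pf}[Proof of (i) of Theorem \ref{free}]
Let $N$ be a pointed space with a periodic action and let $C$ be its reduced singular chain complex. Define ${\cal H}_*(N)$ as the homology of the total complex of
$$C\stackrel{t-1}{\longrightarrow}C\longrightarrow C_G\otimes\zi,$$
where the three columns are placed in degrees $2,1,0$. The functor $M\mapsto M_G\otimes\zi$ is exact on modules with periodic action. Hence ${\cal H}_*$ has the exact sequences of a homology theory and can be computed by the spectral sequence of the columns.

Put $M_q=\tilde H_q(N)$ and let $\iota_q:(M_q)_G\lo (M_q)_G\otimes\zi$ be the natural map. The spectral sequence gives a natural edge homomorphism ${\cal H}_{n+2}(N)\lo (M_n)^G$, and a filtration of ${\cal H}_{n+2}(N)$ whose quotients are subquotients of
$$(M_n)^G,\qquad\ker\iota_{n+1},\qquad{\rm coker}\,\iota_{n+2}.$$
This description is compatible with direct limits. By (i) of Proposition \ref{cyclic}, all three groups vanish in the limit over $m$ for each of the quotients in $(*)$. Hence $\varinjlim{\cal H}_{n+2}(N_m)=0$. So in Procedure 1 any given class of ${\cal H}_{n+2}(Y_+)$ lifts to $(W_m)_+$ for large $m$.

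A class also lifts along any map whose cone has $M_q=0$ for $q\leq n+2$. This applies to Procedure 2 with $2a>n+2$, and to the inclusion of the $(n+2)$-skeleton of an invariant triangulation.

Start with $Y_0=S^n$ and the trivial action. The fundamental cycle, placed in the column of degree $2$, gives a class $z_0\in{\cal H}_{n+2}((Y_0)_+)$ with edge image $[S^n]$. Carry out the construction, passing to the $(n+2)$-skeleton after each step and lifting $z_0$ to compatible classes $z_i$. We get a free action on $Z=\varprojlim Y_i$ with $\dim Z\leq n$, and $X=Z/G=\varprojlim Y_i/G$ has $\dim X\leq n+2$.

The edge images of the $z_i$ are compatible invariant classes in $H_n(Y_i)$ lying over $[S^n]$. Evaluation on them is a $t$-invariant epimorphism $H^n(Z;D)=\varinjlim H^n(Y_i;D)\lo D$. Thus $\dim Z=n$, and $t-1$ is not onto on $H^n(Z;D)$.

On the other hand, $t-1$ is onto on the locally constant functions $G\lo D$, because each such function has sum zero over $\z_{p^m}$ for large $m$. Since the action is free, the sequence of sheaves
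$$0\lo D\lo\pi_*D\stackrel{t-1}{\longrightarrow}\pi_*D\lo 0$$
on $X$ is exact, where $\pi:Z\lo X$ is the projection. Therefore $H^{n+1}(X;D)\neq 0$. By Proposition \ref{yang}, $H^{n+1}(X;\zi)=0$. Hence $H^{n+2}(X;\z)\neq 0$ and $\dim X=n+2$.
\end{pf}

For (ii) we use equivariant complex $K$-theory \cite{segal}. Products in $K$-theory were proposed as a tool for $p$-adic actions by Williams \cite{williams} and Dranishnikov \cite{dr-hs}. The way we control the losses at each step is borrowed from almost ring theory \cite{gr}.

In the representation ring $R(G)$ put $u_j=1-\chi_j$. Then $u_0=0$, $u_{j+1}$ divides $u_j$, and $u_j\equiv u_{j+1}^p$ mod $p$. The ring $R(G)/p$ is the union of its subrings $\z_p[u_j]/(u_j^{p^j})$. For a positive $\alpha=a/p^j$ write $u^\alpha=u_j^a\in R(G)/p$. This is well defined, $u^\alpha u^\beta=u^{\alpha+\beta}$, and $u^\alpha\neq 0$ for $\alpha<1$.

For an open subgroup $H\subset G$ and a compact pointed $H$-space $N$ let
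$$h^*_H(N)=\tilde K_H^*(N\wedge(S^1\cup_p e^2))$$
be $K$-theory with coefficients mod $p$. It is an $R(H)$-module annihilated by $p^2$, and $K_G(Y)/p$ is a submodule of $h^0_G(Y_+)$. We use three standard properties.

\begin{itemize}
\item $h^*_G(G_+\wedge_HN)=h^*_H(N)$.
\item For a $G$-space $N$ there is a natural $R(G)$-linear transfer $\tr:h^*_H(N)\lo h^*_G(N)$, given by the direct image of bundles. For $N=G_+\wedge_HN'$ it restricts to the inverse of the previous isomorphism on the classes supported on $N'$.
\item Let $V'$ be a sum of characters $\chi$ of $H$, with one-point compactification $S^{V'}$. By the Thom isomorphism, the image of the restriction $h^*_H(N\wedge S^{V'})\lo h^*_H(N)$ consists of the multiples of the Euler class $\lambda(V')=\prod(1-\chi)$.
\end{itemize}

Call an inverse sequence $M_m$ of $R(G)$-modules annihilated by $p^2$ {\bf negligible} if for all $m$ and $j$ there is $m'\geq m$ such that $u_j$ annihilates the image of $M_{m'}\lo M_m$.

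Suppose that $M'_m\lo M_m\lo M''_m$ is an exact sequence of such inverse sequences and that the outer ones are negligible. Then so is the middle one. Indeed, apply the definition with $j+2$ in place of $j$, first to $M'$ and $m$ to get $m_1$, and then to $M''$ and $m_1$ to get $m_2$. Then $u_{j+2}^2$ annihilates the image of $M_{m_2}\lo M_m$. So does $u_j$, because $u_j=1-(1-u_{j+2})^{p^2}$ lies in the ideal $(p^2,u_{j+2}^2)$.

\begin{proposition}\label{negligible}
For every $r$ the sequence $h^*_G(E_m(r))$ is negligible.
\end{proposition}

\begin{pf}
Let $m$ and $j$ be given. We may assume $j\geq m$, and we take $m'=j+1+2p^2$.

For a non-empty $S\subset I_{m'}$ let $H_S\subset G$ be its stabilizer and let $V_S=(\re^n)^S$. Let $\rho_S:E_{m'}\lo S^{V_S}$ be the projection to the factors indexed by $S$, followed by the collapse to their smash product. This map is $H_S$-equivariant.

We first show that $h^*_G(E_{m'})$ is additively generated by the classes $\tr\,\rho_S^*(b)$ with $b\in h^*_{H_S}(S^{V_S})$. Let $E^q\subset E_{m'}$ consist of the points whose support has at most $q$ elements. Then $E^q/E^{q-1}=\bigvee_{|S|=q}S^{V_S}$, so $h^*_G(E^q/E^{q-1})$ is the sum of the groups $h^*_{H_S}(S^{V_S})$ over representatives $S$ of the orbits. For $|S|=q$ the map $\rho_S$ collapses $E^{q-1}$, is the identity on the sphere indexed by $S$, and is constant on the other spheres. Hence $\tr\,\rho_S^*(b)$ is defined on $E_{m'}/E^{q-1}$, and restricts to $b$ in the summand of $S$ and to zero in the others. Thus every class on $E_{m'}/E^{q-1}$ comes, modulo our generators, from $E_{m'}/E^q$. Induction on $q$ proves the assertion.

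Now consider a generator $\tr\,\rho_S^*(b)$ and let $H_S=G_l$. If $l\geq j$ then $u_j$ restricts to zero in $R(G_l)$, so it annihilates this generator.

Assume that $l<j$. We show that $\rho_S^*(b)$ restricts to zero on $E_m$. The group $G_l/G_{m'}$ acts freely on $S$, so $V_S$ contains its real regular representation. For $j+2\leq i\leq m'$ the group $G_l$ has $p^{i-l-1}(p-1)$ characters with kernel $G_i$. None of them is real, so they form at least $p^{i-l-2}$ conjugate pairs. Therefore $V_S=V''\oplus V'$, where $V'$ is a sum of complex characters, with $p^{i-l-2}$ of them having kernel $G_i$ for each of these $2p^2$ values of $i$.

The subgroup $G_j$ fixes $E_m$ pointwise and fixes no non-zero vector of $V'$. Hence $\rho_S(E_m)\subset S^{V''}$, and the restriction of $\rho_S^*(b)$ to $E_m$ is a multiple of $\lambda(V')$. A character of $G_l$ with kernel $G_i$ is a power of $\chi_i|G_l$, so $\lambda(V')$ is divisible by
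$$\prod_{i=j+2}^{m'}u_i^{p^{i-l-2}} .$$
Each of these $2p^2$ factors is congruent to $u_{l+2}$ mod $p$, and $u_{l+2}^{p^2}\equiv u_l=0$ in $R(G_l)/p$. So the product of any $p^2$ of the factors is divisible by $p$, and $\lambda(V')$ is divisible by $p^2$. The restriction is therefore zero.
\end{pf}

\begin{pf}[Proof of (ii) of Theorem \ref{free}]
Let $n=1$. Call a $G$-polyhedron $Y$ {\it large} if $u^\alpha\neq 0$ in $K_G(Y)/p$ for some $\alpha>1/p$. A point is large. We check that both procedures can be performed so as to preserve this property.

Consider Procedure 1. Under the identification of $G_l$ with $G$, the element $u_j$ restricts to $u_{j-l}$ for $j\geq l$. So by $(*)$ and Proposition \ref{negligible} the sequence $h^*_G(N_m)$ is negligible. Choose $j$ with $\beta=\alpha-p^{-j}>1/p$. The maps $h^0_G(N_m)\lo h^0_G(Y_+)$ are compatible with the sequence, so for large $m$ their images are annihilated by $u_j$. These images are the kernels of $\omega_m^*$. Since $u_ju^\beta=u^\alpha\neq 0$ on $Y$, we get $u^\beta\neq 0$ on $W_m$. Thus $W_m$ is large.

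In Procedure 2 take $a=2p^j$. The kernel of the map from $h^0_G(Y_+)$ to $h^0_G((Y\times S(a\chi_j))_+)$ consists of the multiples of $u_j^{2p^j}\in p^2R(G)$. So it is zero.

Starting from a point we obtain a free action on $Z=\varprojlim Y_i$, with $\dim Z\leq 1$ and all $Y_i$ large. Suppose that $X=Z/G$ is finite-dimensional. Choose $j$ with $p^{j-1}>\dim X$, and let $V$ be the sum of $p^{j-1}$ copies of $\chi_j$. The map $Z/G_j\lo X$ is a covering, so $Z\times_GV$ is a vector bundle over $X$. Its rank exceeds $\dim X$, so it has a nowhere zero section. This section is an equivariant map $Z\lo V\setminus\{0\}$.

Approximate this map by one that factors through a map $Y_i\lo V$, and average the latter over $G$. After increasing $i$ we get an equivariant map $Y_i\lo V\setminus\{0\}$. Then $\lambda(V)=u_j^{p^{j-1}}$ vanishes in $K_G(Y_i)$. Hence $u^{1/p}=0$ in $K_G(Y_i)/p$, which contradicts the largeness of $Y_i$.

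Thus $\dim X=\infty$. Finally $\dim Z=1$, because the open map $Z\lo X$ would send a $0$-dimensional compactum onto a $0$-dimensional one.
\end{pf}

\section{Proof of Theorem \ref{sharp}}

Infinite-dimensional orbit spaces satisfy a further condition, which for finite-dimensional compacta follows from $\dim_{\z_p}X\leq n+2$ by (2).

\begin{proposition}\label{join}
If $G$ acts on a compactum $Z$ with $\dim Z\leq n$, then $L=S^n*K(\z_p,n+1)$ is an absolute extensor for $X=Z/G$.
\end{proposition}

\begin{pf}
By Proposition \ref{yang} and (4), the non-free orbits lie in a $G_\delta$-set $A\subset X$ with $\dim A\leq n$. The set $X\setminus A$ is a countable union of compacta over which the action is free. By Proposition \ref{yang} each of them has $\dim_{\z_p}\leq n+1$. Now apply (1), (4) and (3).
\end{pf}

\begin{pf}[Proof of Theorem \ref{sharp}]
We use Dranishnikov's construction \cite{dr-alex}, with the Morava $K$-theory $\kappa_*=K(n+1)_*$ at the prime $p$ in place of complex $K$-theory. By Ravenel and Wilson \cite{ravenel-wilson} (see the appendix of \cite{jw} for $p=2$), the reduced $\kappa_*$-homology of $K(\z_p,q)$ is non-zero for $q=n+1$ and zero for $q=n+2$. It also vanishes for $K(\zi,1)$, since the coefficients of $\kappa_*$ are annihilated by $p$. Represent these spaces by countable simplicial complexes.

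The complex $L$ of Proposition \ref{join} is an iterated suspension of $K(\z_p,n+1)$. So there are a finite subcomplex $L_0\subset L$ and a class $a\in\tilde\kappa_*(L_0)$ whose image in $\tilde\kappa_*(L)$ is non-zero. Let $Y_0$ be the cone over $L_0$ and take $z_0\in\kappa_*(Y_0,L_0)$ with $\partial z_0=a$. We construct an inverse sequence of compact polyhedra $Y_i$ with PL bonding maps, and compatible classes $z_i\in\kappa_*(Y_i,L_i)$, where $L_i$ is the preimage of $L_0$.

Let $f$ be a partial map of $Y_i$ to $K$, where $K$ is $K(\z_p,n+2)$ or $K(\zi,1)$. Extend $f$ over a neighborhood $U$ as in Procedure 1, and put
$$W=\{(y,v)\in Y_i\times K:\ v=f(y)\mbox{ if }y\in U\}.$$
The projection $W\lo Y_i$ resolves $f$. Over each open simplex of a suitable triangulation it is a product whose fiber is a point or $K$. So it induces isomorphisms in $\kappa_*$ over $Y_i$ and over $L_i$, and $z_i$ lifts. The lift is carried by the part of $W$ in which $v$ lies in a large finite subcomplex of $K$. We take this part as $Y_{i+1}$.

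By Proposition \ref{scheme} we can arrange that $X=\varprojlim Y_i$ has $\p X\leq 1$ and $\dim_{\z_p}X\leq n+2$. The map $\varprojlim L_i\lo L_0\subset L$ does not extend over $X$. Otherwise $L_i\lo L$ would extend over $Y_i$ for some $i$, and so would send $\partial z_i$ to zero, contrary to the choice of $a$.

By Proposition \ref{join}, $X$ is not the orbit space of an action on a compactum of dimension at most $n$. By Theorem \ref{main} it is infinite-dimensional. In particular $\p X\neq 0$.
\end{pf}

\section{Concluding remarks}

\begin{pf}[Proof of Corollary \ref{list}]
The orbit map has $0$-dimensional fibers, so $\dim Z\leq\dim Z/G$. The upper bounds for finite-dimensional orbit spaces follow from Proposition \ref{yang} and (1).

By Dranishnikov's realization theorem (see \cite{dr-survey}) there is a compactum $X$ with
$$\dim X=n+3,\qquad\dim_{\z_p}X=\dim_{\z_{p^\infty}}X=n+2,\qquad\p X=1,$$
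since these values satisfy the Bockstein inequalities. Theorem \ref{main} gives $X=Z/G$ with $\dim Z\leq n$, and the upper bound forces $\dim Z=n$.

The smaller values are obtained from this example, and in the free case from (i) of Theorem \ref{free}. Restrict the action to the preimage of a closed set of the required dimension, and add a disjoint copy of $G\times[0,1]^n$. Adding the same copy to the example in (ii) of Theorem \ref{free} gives the value $\infty$.
\end{pf}

The concluding section of \cite{levin} asserts that an $(n+3)$-dimensional compactum with $\p\leq n-1$ is never the orbit space of an action on an $n$-dimensional compactum. For $n\geq 2$ the example just constructed shows that this is incorrect. The assertion is derived there from the inequality $\dim_{\z_{p^\infty}}Z/A_p\leq\dim_{\z_{p^\infty}}Z+2$, which is quoted without proof, and this inequality fails for non-free actions. Indeed, in our example $\dim_{\mathbb Q}Z=1$ and $\dim Z=n$, so $\dim_{\z_{p^\infty}}Z\leq n-1$ by the Bockstein inequalities, while $\dim_{\z_{p^\infty}}X=n+2$. The main theorem of \cite{levin} does not use this inequality.

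If $\dim X\geq n$, the compactum $Z$ in Theorem \ref{main} can be taken of dimension exactly $n$: collapse to a point each orbit lying over a fixed closed $n$-dimensional subset of $X$. So Theorem \ref{main} contains the theorem of \cite{levin}, and its case $n=1$ answers both questions of the first problem posed there affirmatively.

The second problem of \cite{levin} concerns actions with $\dim Z=n$ and $\dim X=n+2$ that are free outside a subset of $X$ of dimension at most $n-1$. They exist by Theorem \ref{free}. But they do not produce every $(n+2)$-dimensional $X$ with $\p X\leq n$, because for such actions the proof of Proposition \ref{yang} gives $\dim_{\z_p}X\leq n+1$.

Theorem \ref{main} has no analogue for free actions in terms of cohomological dimension. For $n=1$ the orbit space in (i) of Theorem \ref{free} has $\dim=3$, $\p=1$ and $\dim_{\z_p}=2$, and these values determine all its cohomological dimensions. Levin \cite{levin-free} constructed a compactum with the same values that is not the orbit space of a free action on a $1$-dimensional compactum.

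We have not characterized the infinite-dimensional orbit spaces.

\begin{problem}
Which infinite-dimensional compacta are orbit spaces of actions of $A_p$ on compacta of dimension at most $n$? In particular, is every compactum $X$ with $\p X=\dim_{\z_p}X=1$ the orbit space of an action on a finite-dimensional compactum?
\end{problem}

\begin{thebibliography}{99}

\bibitem{brw} G. E. Bredon, F. Raymond and R. F. Williams, $p$-adic groups of transformations, Trans. Amer. Math. Soc. 99 (1961), 488--498.

\bibitem{dr-alex} A. N. Dranishnikov, On a problem of P. S. Aleksandrov, Mat. Sb. 135(177) (1988), 551--557.

\bibitem{dr-ext} A. N. Dranishnikov, Extension of mappings into CW-complexes, Mat. Sb. 182 (1991), 1300--1310.

\bibitem{dr-split} A. N. Dranishnikov, On the mapping intersection problem, Pacific J. Math. 173 (1996), 403--412.

\bibitem{dr-survey} A. N. Dranishnikov, Cohomological dimension theory of compact metric spaces, arXiv:math/0501523.

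\bibitem{dr-hs} A. N. Dranishnikov, On some problems related to the Hilbert--Smith conjecture, arXiv:1504.07277.

\bibitem{dw} A. N. Dranishnikov and J. E. West, Compact group actions that raise dimension to infinity, Topology Appl. 80 (1997), 101--114; see also arXiv:math/0212329.

\bibitem{dydak} J. Dydak, Cohomological dimension and metrizable spaces. II, Trans. Amer. Math. Soc. 348 (1996), 1647--1661.

\bibitem{gr} O. Gabber and L. Ramero, Almost ring theory, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{jw} D. C. Johnson and W. S. Wilson, The Brown--Peterson homology of elementary $p$-groups, Amer. J. Math. 107 (1985), 427--453.

\bibitem{levin-rational} M. Levin, Resolving rational cohomological dimension via a Cantor group action, arXiv:1309.7489.

\bibitem{levin-rw} M. Levin, On Raymond--Williams' example, arXiv:1909.12660.

\bibitem{levin} M. Levin, On $p$-adic actions raising dimension by $2$, arXiv:1910.01476.

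\bibitem{levin-free} M. Levin, Resolving compacta by free $p$-adic actions, Fund. Math. 255 (2021), 181--207.

\bibitem{openai} OpenAI, The Hilbert--Smith conjecture in every finite dimension, preprint, September 2026, github.com/openai/math.

\bibitem{ravenel-wilson} D. C. Ravenel and W. S. Wilson, The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture, Amer. J. Math. 102 (1980), 691--748.

\bibitem{rw0} F. Raymond and R. F. Williams, Examples of $p$-adic transformation groups, Bull. Amer. Math. Soc. 66 (1960), 392--394.

\bibitem{rw} F. Raymond and R. F. Williams, Examples of $p$-adic transformation groups, Ann. of Math. (2) 78 (1963), 92--106.

\bibitem{segal} G. Segal, Equivariant $K$-theory, Publ. Math. IH\'ES 34 (1968), 129--151.

\bibitem{swan} R. G. Swan, The homology of cyclic products, Trans. Amer. Math. Soc. 95 (1960), 27--68.

\bibitem{williams} R. F. Williams, The construction of certain $0$-dimensional transformation groups, Trans. Amer. Math. Soc. 129 (1967), 140--156.

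\bibitem{yang} C.-T. Yang, $p$-adic transformation groups, Michigan Math. J. 7 (1960), 201--218.

\end{thebibliography}

\end{document}
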